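# Representation-tame algebras are homologically tame

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the little and big finitistic dimensions of a tame finite dimensional algebra are equal and finite. This settles, for all tame algebras, the problem raised by Huisgen-Zimmermann and reopened by Ringel for special biserial ones.

## 1. Introduction and conventions

The finite dimensional representations of a tame algebra $\Lambda$ come in one-parameter families, but no comparable description of its infinite dimensional representations is available. Our goal is to show that, nevertheless,
$$\operatorname{fin\,dim}\Lambda=\operatorname{Fin\,dim}\Lambda<\infty\qquad\text{for every tame algebra }\Lambda$$
(Theorem 5.1). Here $\operatorname{fin\,dim}$ and $\operatorname{Fin\,dim}$ are the suprema of the finite projective dimensions of the finitely generated, respectively arbitrary, left modules. Algebras satisfying this conclusion are called *homologically tame*.

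The problem goes back to Bass [4]. For general algebras, equality fails by an example of Huisgen-Zimmermann [10], the difference is unbounded (Smalø [21]), and an algebra of infinite little finitistic dimension has recently been presented in [17]. For special biserial algebras, finiteness of $\operatorname{fin\,dim}$ was proved by Erdmann, Holm, Iyama and Schröer [8]. The main theorem of [11] asserts that special biserial algebras realize the pairs $(\operatorname{fin\,dim},\operatorname{Fin\,dim})=(r+1,2r+1)$, and it is conjectured there that no larger discrepancy occurs. Ringel [18] found that the two dimensions in fact agree in those examples, and asked whether all special biserial algebras are homologically tame. Our theorem shows that the examples cannot be repaired: the exact discrepancy is zero, throughout the tame case.

The closest recent work is that of Chen, Chen, Wen and Xia [5] on the Auslander–Reiten translation and representation dimension of tame algebras. They show that the modules generated by the radical form a category of finite type. Proposition 2.2 and Corollary 2.3 belong to this circle of ideas, and we claim no priority for them. Our contribution is the equality of the two dimensions.

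The plan is as follows. Section 2 resolves an arbitrary module by two terms built from finitely many indecomposables. Its projective dimension is then expressed through injectivity and surjectivity of certain infinite matrices. Section 3 shows that such conditions have a nonzero numerical solution. Section 4 turns numerical solutions into finite complexes with three terms. Section 5 extracts the required finitely generated module.

*Notation and terminology.* Except in the final remark, the base field $K$ is algebraically closed. The letters $\Lambda,\Delta,\Gamma$ denote finite dimensional algebras. Their modules are left modules, finite dimensional unless said to lie in $\Gamma\text{-Mod}$. We write $D$ for $K$-duality and $\tau$ for the Auslander–Reiten translate. A *brick* is a module with endomorphism ring $K$. We put ${}^\perp F=\{Y\mid\operatorname{Hom}(Y,F)=0\}$.

An exact sequence $\delta\colon 0\to U\to Q\to C\to0$ has the *defects*
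$$\delta^*(N)=\operatorname{coker}\bigl(\operatorname{Hom}(N,Q)\to\operatorname{Hom}(N,C)\bigr),\qquad \delta_*(N)=\operatorname{coker}\bigl(\operatorname{Hom}(Q,N)\to\operatorname{Hom}(U,N)\bigr).$$
Auslander's defect formula says that $\delta_*(\tau N)\cong D\delta^*(N)$, naturally in $\delta$. We refer to [3] for this and for the Harada–Sai lemma.

The modules filtered by pairwise Hom-orthogonal bricks $W_1,\dots,W_s$ form an exact abelian subcategory $\operatorname{Filt}(W_1,\dots,W_s)$ with simple objects $W_i$. Its objects of Loewy length at most $\ell$ form a category $\operatorname{Filt}_\ell(W_1,\dots,W_s)$, equivalent to the module category of a finite dimensional algebra.

A *weight* is an additive map $\theta\colon K_0(\Gamma\text{-mod})\to\mathbb R$. Following King [15], a module is *$\theta$-semistable* if $\theta$ vanishes on it and is $\le0$ on its submodules. These modules form an abelian category, whose simple objects are called *$\theta$-stable*.

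For a complex $C^\bullet$ of projectives, $H^j(C^\bullet,T)$ denotes the $j$-th cohomology of $\operatorname{Hom}(C^\bullet,T)$. A *presentation* $\sigma$ is a complex $P^{-1}\to P^0$ of finitely generated projectives; morphisms are taken up to homotopy. Its weight is $T\mapsto\dim H^0(\sigma,T)-\dim H^1(\sigma,T)$, and $T$ is *perpendicular* to $\sigma$ if both spaces vanish. We have $\operatorname{Hom}(\sigma,\sigma'[1])=H^1(\sigma,\operatorname{coker}\sigma')$, and call $\sigma$ *rigid* if this vanishes for $\sigma'=\sigma$. For the minimal presentation $\sigma_N$ of $N$, we denote the weight by $g_N$ and put
$$E(N,T)=H^1(\sigma_N,T)\cong D\operatorname{Hom}(T,\tau N).$$

An integral weight determines a pair $P^{-1},P^0$ without common summands. We need two facts about general elements of $\operatorname{Hom}(P^{-1},P^0)$.

**(P1)** A general presentation is a direct sum of general indecomposable presentations $\omega_i$ with $\operatorname{Hom}(\omega_i,\omega_j[1])=0$ for $i\ne j$. The orbit of any $\sigma$ has codimension $\dim\operatorname{Hom}(\sigma,\sigma[1])$. See [7], in particular Theorem 4.4, and [1].

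**(P2)** Given an integral weight $\theta$ and a module $T$, the general presentation $\omega$ of weight $m\theta$ satisfies $\dim H^0(\omega,T)=m\max_{T'\subseteq T}\theta(T')$ for sufficiently divisible $m$. So $H^0(\omega,T)=0$ if $\theta\le0$ on the submodules of $T$, and $H^1(\omega,T)=0$ if $\theta\ge0$ on its factor modules.

In characteristic zero, (P2) is [9, Theorem 3.6]. In general it follows from the theorem on noncommutative rank [13]: for a space $\mathcal L$ of linear maps $U\to U'$ and sufficiently divisible $m$, a general element of $\mathcal L\otimes M_m(K)$ has kernel of dimension $m\max_{U_0\subseteq U}(\dim U_0-\dim\mathcal LU_0)$. Indeed, take $\mathcal L=\operatorname{Hom}(P^{-1},P^0)$ and $U=\operatorname{Hom}(P^0,T)$. If $T'$ is the sum of the images of the maps in $U_0$, then $U_0\subseteq\operatorname{Hom}(P^0,T')$ and $\mathcal LU_0=\operatorname{Hom}(P^{-1},T')$.

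*Background on tame algebras.* We count representation-finite algebras as tame. Our auxiliary algebras need not be tame, so we require a relative notion. Call a class of modules *tame* if every algebraic family in it, over an irreducible variety and with at most $s$ indecomposable summands in each member, has an isomorphism class of codimension at most $s$. The preimage of a tame class under a fully faithful tensor functor is tame, because such a functor takes a family to a family over a dense open subset. This applies to the inclusion of a category $\operatorname{Filt}_\ell$.

**Theorem 0** (see [6], in particular Theorem D). *Let $\Delta$ be a factor algebra of a tame algebra. Then $\Delta$ is tame, and $\Delta\text{-mod}$ is a tame class. In each dimension, all but finitely many indecomposable $\Delta$-modules $M$ satisfy $\tau M\cong M$.*

The assertion about $\Delta\text{-mod}$ holds because the modules of a given dimension with at most $s$ summands lie in finitely many families of dimension at most $s$.

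## 2. Defects and syzygies over tame algebras

**Proposition 2.1.** *Let $\mathcal X$ be a tame class closed under extensions, and $\delta\colon0\to U\to Q\to C\to0$ an exact sequence.*

**(a)** *If $C\in\mathcal X$, then $\dim\delta_*(N)$ is bounded on the indecomposables $N\in\mathcal X$ with $\delta^*(N)=0$.*

**(b)** *If $U\in\mathcal X$, then $\dim\delta^*(N)$ is bounded on the indecomposables $N\in\mathcal X$ with $\delta_*(N)=0$.*

*Proof.* By duality, it suffices to prove (a). Put $\gamma=1+\dim\operatorname{Hom}(Q,C)+\dim\delta_*(Q)$. Let $\widetilde Q\to Q$ be the pullback of $Q^s\to C^s$ along the map $Q\to C^s$ given by a basis of $\operatorname{Hom}(Q,C)$. We show that $e=\dim\delta_*(N)\le4\gamma$, provided $N$ is not a summand of $U\oplus\widetilde Q$.

Choose maps $\xi_1,\dots,\xi_e\colon U\to N$ whose classes form a basis adapted to a composition series $G_1\subset\dots\subset G_e$ of the $\operatorname{End}(N)$-module $\delta_*(N)$. An automorphism $u$ of $N^a$ preserves the filtration $G_j\otimes K^a$ of $\delta_*(N^a)$, and acts on all its factors by the same matrix $\bar u\in GL_a(K)$.

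Let $c\ge1$, $a=2\gamma c$ and $b=ec$. A tuple $x=(x_{jk})$ of vectors in $K^a$, with $j\le e$ and $k\le c$, defines a map $U^b\to N^a$ with components $\xi_j\otimes x_{jk}$. Pushing out $\delta^b$ gives a family of extensions
$$0\to N^a\xrightarrow{i}M_x\to C^b\to0$$
in $\mathcal X$, with epimorphisms $(i,q)\colon N^a\oplus Q^b\to M_x$ having kernel $U^b$. A map to $M_x$ factors through $(i,q)$ whenever the induced map to $C^b$ lifts to $Q^b$. This applies to all maps from $N$, and to all composites $\widetilde Q\to Q\to M_x$.

Let $\varphi\colon M_x\to M_{x'}$ be an isomorphism, and write
$$\varphi i=i'u+q'v,\qquad\varphi^{-1}i'=iu'+qv'.$$
Since $\delta^*(N)=0$, the map $v$ lifts to $\tilde v\colon N^a\to\widetilde Q^b$. Hence $\varphi^{-1}q'v=(iu''+qv'')\tilde v$ for suitable $u'',v''$, and
$$i(1-u'u-u''\tilde v)=q(v'u+v''\tilde v).$$
Thus $1-u'u$ factors through $U^b\oplus\widetilde Q^b$. It therefore lies in the radical, and $u$ is invertible.

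Let $L\subseteq\delta_*(N^a)$ be the preimage under $\delta_*(i')$ of the image of $\delta_*(q')$. It depends only on $x'$. An element of $\ker\delta_*(i')$ is the restriction of a map $Q\to M_{x'}$, and is zero if the induced map $Q\to C^b$ is zero. Consequently $\dim L\le\gamma b$.

As $\delta_*(i)$ kills $\xi_j\otimes x_{jk}$, we have $\delta_*(u)(\xi_j\otimes x_{jk})\in L$. So $\bar u x_{jk}$ lies in the $j$-th graded piece $L_j\subseteq K^a$ of $L$. The isomorphism class of $x'$ thus has dimension at most
$$a^2+c\sum_j\dim L_j\le4\gamma^2c^2+\gamma ec^2.$$
The parameter space has dimension $2\gamma ec^2$, while $\dim M_x$ is linear in $c$. Letting $c\to\infty$, tameness gives $e\le4\gamma$. ∎

A module is *torsionless* if it embeds in a projective module. The sequences below are approximations in the style of Auslander and Bridger [2].

**Proposition 2.2.** *Let $\Delta$ be tame, without nonzero projective-injective modules. Then $\Delta$ has only finitely many indecomposable torsionless modules. Moreover, there is $V\in\Delta\text{-mod}$ with $\operatorname{Ext}^1(V,\Delta)=0$ such that every $M\in\Delta\text{-Mod}$ admits an exact sequence*
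$$0\to P\to N\to M\to0$$
*with $P$ projective and $N\in\operatorname{Add}V$.*

*Proof.* Let $U$ be indecomposable, torsionless and nonprojective. Its minimal left $\operatorname{add}\Delta$-approximation gives $0\to U\to P_U\to N_U\to0$ with $\operatorname{Ext}^1(N_U,\Delta)=0$. The map $P_U\to N_U$ is a projective cover and $N_U$ has no projective summand, so $N_U$ is indecomposable.

Apply Proposition 2.1(a) to $N_U$ and an injective envelope of $\Delta$. It shows that the sum of the images of all maps $D\Delta\to N_U$ has bounded codimension. Apply it next to $U$ and a projective cover of $D\Delta$. Every map $U\to D\Delta$ extends to $P_U$ and hence lifts to this cover, so $\operatorname{Ext}^1(D\Delta,U)$ has bounded dimension. Thus the maps $D\Delta\to N_U$ which lift to $P_U$ form a subspace of bounded codimension. By hypothesis, all maps $D\Delta\to P_U$ land in the radical. It follows that the top of $N_U$ has bounded dimension, and so do $P_U$ and $U$.

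The category of torsionless modules has left almost split maps: compose those of $\Delta\text{-mod}$ with the projection onto the largest torsionless factor module. Factor a nonzero map from an indecomposable projective to $U$ repeatedly through these. By the Harada–Sai lemma, $U$ is reached in boundedly many steps. Hence there are finitely many $U$.

Put $V=\Delta\oplus\bigoplus_UN_U$, and take $0\to\Omega\to P_0\to M\to0$ with $P_0$ projective. The module $\Omega$ is a direct limit of modules in $\operatorname{add}L$, where $L=\Delta\oplus\bigoplus U$. Since flat $\operatorname{End}(L)$-modules are projective, $\Omega\in\operatorname{Add}L$. So there is a sequence $0\to\Omega\to P\to N_0\to0$ with $P$ projective and $N_0\in\operatorname{Add}V$. The pushout $N$ of $P\leftarrow\Omega\to P_0$ satisfies $N/P\cong M$ and $N\cong P_0\oplus N_0$. ∎

If instead $\Delta$ has an indecomposable projective-injective module $\Delta e$, we use the standard *rejection* argument. Split off from $M\in\Delta\text{-Mod}$ a maximal direct sum of copies of $\Delta e$. The complement contains no copy of $\Delta e$, so it is annihilated by the nonzero ideal generated by $\operatorname{soc}\Delta e$.

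**Corollary 2.3.** *If $\Lambda$ is tame, then $\operatorname{fin\,dim}\Lambda<\infty$.*

*Proof.* Repeated rejection and Proposition 2.2 give $V\in\Lambda\text{-mod}$ such that every finite dimensional module is the cokernel of a monomorphism in $\operatorname{add}V$. Igusa and Todorov [12] proved that the finite projective dimensions of such cokernels are bounded. ∎

## 3. Weights for tame torsion classes

**Proposition 3.1.** *Let $\mathcal T$ be a tame torsion class over $\Gamma\ne0$, and $A\in\mathcal T$. There is a nonzero weight which is $\ge0$ on the factor modules of $A$ and $\le0$ on the torsionfree modules.*

We obtain this weight as a limit of normalized weights $g_N$. To find suitable $N$, we use two kinds of *test sequences* $\delta\colon0\to U\to Q\to C\to0$ in $\mathcal T$.

**(I)** $\operatorname{Ext}^1(U,U)=0$, and $Q$ is the torsion submodule of the injective envelope of $U$. For $N\in\mathcal T$ we then have $\operatorname{Ext}^1(N,Q)=0$ and $\delta^*(N)=\operatorname{Ext}^1(N,U)$.

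**(II)** $U$ is a brick, and $Q$ is its injective envelope in some $\operatorname{Filt}_m(U)$.

**Lemma 3.2.** *For each test sequence $\delta$ there is a constant $c$ with the following property. Every $N\in\mathcal T$ is a factor module of some $N'\in\mathcal T$ such that $\delta^*(N')=0$, and each indecomposable summand of $N'$ is a summand either of $Q$ or of a module mapping onto $N$ with kernel of dimension at most $c$.*

*Proof.* We first construct $0\to L\to N'\to N\to0$ in $\mathcal T$ such that $\delta^*(N')=0$ and all maps $L\to Q$ extend to $N'$. In case (I), take the universal extension, with $L=U^b$.

In case (II), put $\mathcal A=\operatorname{Filt}_m(U)$. Left exact functors on $\mathcal A$ are representable, so there is a universal map $N\to\overline N$ into $\mathcal A$. Let $0\to L\to P\to\overline N\to0$ be given by a projective cover in $\mathcal A$, and let $N'$ be its pullback. Comparing the two sequences shows that $\operatorname{Hom}(P,Y)\to\operatorname{Hom}(N',Y)$ is bijective for $Y=Q$. By left exactness, it is bijective for all $Y\in\mathcal A$. Hence $\delta^*(N')=0$. Maps $L\to Q$ extend to $P$, and thus to $N'$.

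Now let $p\colon N'\to N''$ be a retraction onto an indecomposable summand which is not a summand of $Q$. By Proposition 2.1(a), $\dim\delta_*(N'')\le c_0$, with $c_0$ depending only on $\delta$. We assert that $p|_L$ is the sum of a map factoring through $\operatorname{add}Q$ and a map of rank at most $c=c_0\dim Q$.

In case (I), after a change of basis in $U^b$, all but $c_0$ components of $p|_L$ extend to $Q$. In case (II), $p|_L$ factors through the object $H\in\mathcal A$ representing $\operatorname{Hom}(-,N'')$ on $\mathcal A$. Write $H=Q^k\oplus H_0$, where $H_0$ has no summand $Q$. Every map $Q\to H_0$ kills $U$, so $\operatorname{Hom}(U,H_0)=\delta_*(H)=\delta_*(N'')$. Thus $H_0$ embeds in $Q^{c_0}$, which proves the assertion.

Extend the first of the two summands of $p|_L$ to a map $w\colon N'\to N''$ factoring through $\operatorname{add}Q$. Then $p-w$ is still a split epimorphism. It kills a submodule $L_0\subseteq L$ of codimension at most $c$, so $N''$ is a summand of $N'/L_0$. ∎

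*Proof of Proposition 3.1.* If $\mathcal T=0$, take $-\dim$. Otherwise we may assume that the sum $A_0$ of the simple modules in $\mathcal T$ is a summand of $A$. It suffices to prove
$$\inf_{0\ne N\in\mathcal T}\frac{\dim E(N,A)}{\dim N}=0.\tag{1}$$
Indeed, the weights $g_N/\dim N$ are bounded, and an accumulation point along a minimizing sequence has the required signs. It is positive on $A_0$, because $\dim\operatorname{Hom}(N,A_0)\ge\dim N/\dim\Gamma$.

Since $\tau N$ has no injective summand, a map to $\tau N$ which factors through an injective kills the socle of its source. The Auslander–Reiten formula therefore gives
$$\dim E(N,A)\le\sum_{j\ge0}\dim\operatorname{Ext}^1(N,A/\operatorname{soc}^jA).\tag{2}$$

*Step 1: making the defects small.* Extending a module by a kernel of bounded dimension increases the dimension of any fixed $\delta^*$ by a bounded amount. Let $\Sigma$ be a finite set of test sequences. Apply Lemma 3.2 for its members in turn, each time to the indecomposable summands just obtained. We find that every module in $\mathcal T$ is generated by a class $\mathcal N_\Sigma$ of indecomposables in $\mathcal T$ on which all $\dim\delta^*$, $\delta\in\Sigma$, are bounded.

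Suppose that some $\mathcal N_\Sigma$ has bounded dimension. Then one of its members $N$ has $\operatorname{Ext}^1(N,\mathcal T)=0$. For otherwise each member is a sum of images of nonisomorphisms from $\mathcal N_\Sigma$, and iteration contradicts the Harada–Sai lemma. In this case (2) gives (1).

We may thus assume that there is a net $(N_i)$ of nonzero modules in $\mathcal T$ such that $\dim\delta^*(N_i)$ is *negligible*, meaning $o(\dim N_i)$, for every test sequence $\delta$. For a module $M$, let $rM$ be the largest submodule $M'$ for which
$$\operatorname{Hom}(M,\tau N_i)\to\operatorname{Hom}(M',\tau N_i)$$
has negligible rank. Then $r$ is a subfunctor of the identity, and $r(M/rM)=0$. By the defect formula, $\dim\delta_*(\tau N_i)$ is negligible for every test sequence. This has two consequences.

- *If $0\ne U\in\mathcal T$ and $\operatorname{Ext}^1(U,U)=0$, then $rU\ne0$.* Indeed, the maps $U\to\tau N_i$ factoring through an injective have negligible codimension, so $\operatorname{soc}U\subseteq rU$.
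- *If $U\in\mathcal T$ is a brick with $rU=0$, then $r$ vanishes on $\operatorname{Filt}(U)$.* Indeed, (II) gives $U\cap rQ=rU=0$. Given $0\ne Y\in\operatorname{Filt}_m(U)$, choose $U\subseteq Y$. By induction on length, $rY\subseteq U$. Extending $U\to Q$ to $Y$ shows that $rY\subseteq U\cap rQ=0$.

If $rA=A$, then (1) holds. So assume $rA\ne A$.

*Step 2: an extremal brick.* Every nonzero module has a brick which is both a submodule and a factor module, namely the image of a nonzero endomorphism of minimal rank. Applying this to $A/rA$, we see that $A$ has factor modules $U$ which are bricks with $rU=0$.

In the variety of factor modules $Y$ of $A$, the condition $\operatorname{Hom}(Y,U)\ne0$ defines a closed set $\mathcal V(U)$. Choose $U$ with $\mathcal V(U)$ minimal, and of maximal dimension among the choices giving this set.

We show that a factor module $Y$ of $A$ which embeds in a module of $\operatorname{Filt}(U)$ belongs to $\operatorname{Filt}(U)$. If $Y\ne0$, choose a brick $U'$ which is a submodule and a factor module of $Y$. Then $rU'=0$, and every nonzero submodule of $U'$ maps nontrivially to $U$. Hence $\mathcal V(U')\subseteq\mathcal V(U)$, and equality holds. So there is a nonzero map $U\to U'$. It is injective, since its image maps nontrivially to the brick $U$. Maximality gives $U'\cong U$. Now $Y/U'$ again embeds in a module of $\operatorname{Filt}(U)$, and induction applies.

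*Step 3: conclusion.* Let $P_m$ be the projective cover of $U$ in $\operatorname{Filt}_m(U)$. If the Loewy lengths in $\operatorname{Filt}(U)$ were bounded, some $P_m$ would have no self-extensions, contradicting the two consequences in Step 1. So $\dim P_m\to\infty$.

Put $e=\dim\operatorname{Ext}^1(P_m,U)$, so that the last radical layer of $P_{m+1}$ is $U^e$. The quotients of $P_{m+1}^a$ by subobjects $U^a\subseteq U^{ea}$ form a family of dimension $(e-1)a^2$. Isomorphisms between them lift to automorphisms of $P_{m+1}^a$, which act on $U^{ea}$ through $GL_a(K)$. Tameness gives $e\le2$.

Let $A'$ be a factor module of $A$. By Step 2, it has a factor module $A''\in\operatorname{Filt}(U)$ through which all its maps to $\operatorname{Filt}(U)$ factor. Let $I$ be an injective envelope of $A'$, and $\delta$ the sequence starting with $A'\to I\oplus A''$. Then $\delta_*(P_m)=0$. By Proposition 2.1(b),
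$$\delta^*(P_m)=\ker\bigl(\operatorname{Ext}^1(P_m,A')\to\operatorname{Ext}^1(P_m,A'')\bigr)$$
has bounded dimension. So does $\operatorname{Ext}^1(P_m,A'')$, since $e\le2$. Now (2) bounds $\dim E(P_m,A)$, and (1) follows. ∎

Next we axiomatize the kernel and cokernel of an infinite matrix. Let $h=(h^0,h^1)$ be a pair of additive functors $\Gamma\text{-mod}\to K\text{-Mod}$ which turns each exact sequence $0\to T'\to T\to T''\to0$ into an exact sequence
$$0\to h^0T'\to h^0T\to h^0T''\to h^1T'\to h^1T\to h^1T''\to0.$$
Put $\mathcal F=\ker h^0$ and $\mathcal W=\ker h^0\cap\ker h^1$. Then $\mathcal F$ is a torsionfree class, and the image of any map from $\mathcal W$ to $\mathcal F$ lies in $\mathcal W$. The class $\mathcal W$ is closed under kernels, cokernels and extensions.

A *datum* consists of such a pair $h$ and modules $S\in\mathcal W$, $F\in\mathcal F$ and $X$, subject to
$$\operatorname{Hom}(\mathcal W,F)=0,\qquad\operatorname{Hom}(X,\mathcal F)=0,\qquad\mathcal T={}^\perp F\text{ is tame}.$$
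Its *cone* $\Theta$ consists of the weights which are $\le0$ on the submodules of $S\oplus F$ and $\ge0$ on the factor modules of $S\oplus X$. This is a rational polyhedral cone.

**Proposition 3.3.** *If $\mathcal W\ne\Gamma\text{-mod}$, then $\Theta\ne0$.*

*Proof.* Let $e\ne0$ be an idempotent annihilating exactly those simple modules which lie in $\mathcal W$. The pair $h$ descends to the Serre quotient $e\Gamma e\text{-mod}$. Using the two adjoints of $T\mapsto eT$, one sees that $(eS,eF,eX)$ is again a datum. Its cone pulls back into $\Theta$. So we may assume that no simple module lies in $\mathcal W$. We may then add the simple modules in $\mathcal F$ to $F$, and all other simple modules to $X$.

Let $S_1,\dots,S_k$ be the distinct composition factors of $S$ in $\mathcal W$. For $J\subseteq\{1,\dots,k\}$, consider the modules with no nonzero map to $F$, to $S_i$ for $i\notin J$, or to a proper submodule of any $S_i$. They form a torsion class contained in $\mathcal T$. It contains $X\oplus\bigoplus_{j\in J}S_j$, since images of maps from $\mathcal W$ to $\mathcal F$ lie in $\mathcal W$. Let $\theta_J$ be a weight given by Proposition 3.1 for this class and this module.

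Some convex combination $\theta$ of the $\theta_J$ vanishes on all $S_j$. Otherwise there would be real numbers $c_j$ with $\sum_jc_j\theta_J(S_j)>0$ for all $J$, which fails for $J=\{j\mid c_j<0\}$. Then $\theta\in\Theta$. On each simple module the $\theta_J$ are either all $\ge0$ or all $\le0$, so $\theta\ne0$. ∎

**Corollary 3.4.** *Let $\theta$ lie in the relative interior of $\Theta$, with $\theta(X)=0$. Let $F'$ be the largest $\theta$-semistable submodule of $F$, and $W_1,\dots,W_s$ the distinct stable factors of $S\oplus F'\oplus X$. Choose $\ell$ so that this module lies in $\operatorname{Filt}_\ell(W_1,\dots,W_s)=\Gamma'\text{-mod}$.*

**(a)** *$(h,S,F',X)$ is a datum over $\Gamma'$, with torsion class $\mathcal T\cap\Gamma'\text{-mod}$.*

**(b)** *Every weight in $\Theta$ vanishes on all $W_i$.*

**(c)** *If $F'\oplus X\ne0$, the classes of the $W_i$ in $K_0(\Gamma\text{-mod})$ are linearly dependent.*

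*Proof.* Part (a) holds because maps from semistable modules to $F$ land in $F'$. A defining inequality of $\Theta$ which is an equality at $\theta$ is an equality throughout $\Theta$; this gives (b).

Suppose that $F'\oplus X\ne0$ and that the classes are independent. Since $F'\oplus X\notin\mathcal W$, Proposition 3.3 provides a nonzero weight in the cone over $\Gamma'$. It extends to a weight $\eta$ of $\Gamma$. The inequalities which are equalities at $\theta$ come from $\Gamma'$-submodules of $S\oplus F'$ and $\Gamma'$-factor modules of $S\oplus X$. Hence $\theta+\varepsilon\eta\in\Theta$ for small $\varepsilon>0$, contradicting (b). ∎

## 4. From weights to finite complexes

Throughout this section, $\mathcal T={}^\perp F$ is a tame torsion class over $\Gamma$ with the following property.

**(H)** In each dimension, all but finitely many indecomposables $B\in\mathcal T$ are isomorphic to the torsion submodule of $\tau B$.

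Property (H) passes to smaller torsion classes. For such a module $B$ and any $Y\in\mathcal T$, we have
$$E(B,Y)\cong D\operatorname{Hom}(Y,B),\qquad\operatorname{Ext}^1(Y,B)\hookrightarrow\operatorname{Ext}^1(Y,\tau B)\hookrightarrow D\operatorname{Hom}(B,Y).\tag{3}$$
If $B$ is also a brick, the first formula shows that $g_B(B)=0$ and that $g_B$ is positive on its proper nonzero factor modules. So $B$ is $g_B$-stable.

Fix an integral weight whose general presentation $\omega$ has cokernel in $\mathcal T$. By (P1),
$$\omega=\rho\oplus\beta_1\oplus\dots\oplus\beta_k,$$
with $\rho$ rigid and each $\beta_i$ general, indecomposable and nonrigid, of weight $\theta_i$. By tameness, the general orbit of weight $\theta_i$ has codimension one. So there are infinitely many such orbits, and (H) and (3) show that the general cokernel is a $\theta_i$-stable brick satisfying (3). This applies to $B_i=\operatorname{coker}\beta_i$. By (P1) and (3), $B_i$ is perpendicular to the other summands of $\omega$.

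Let $R$ be the universal localization of $\Gamma$ at $\omega$ [19, Chapter 4]. It is generated by $\Gamma$ and the entries of the inverse of $R\otimes\omega$. We have $R\otimes_\Gamma R=R$ and $\operatorname{Tor}_1^\Gamma(R,R)=0$. Moreover, $R\text{-Mod}$ is the full subcategory of $\Gamma\text{-Mod}$ perpendicular to $\omega$.

Let $\mathcal B$ consist of the cokernels of the presentations of weights $\theta_i$ which are general with respect to the fixed $\omega$. A module $B\in\mathcal B$ of weight $\theta_i$ is perpendicular to $\beta_i$, since $B$ and $B_i$ are nonisomorphic and $\theta_i$-stable. It is perpendicular to the other summands of $\omega$ as before. Thus $B$ is an $R$-module. As $\theta_i$ vanishes on every finite dimensional $R$-module $Y$, the $R$-module $B$ is simple, and
$$\dim\operatorname{Ext}^1(B,Y)\le\dim E(B,Y)=\dim\operatorname{Hom}(B,Y).\tag{4}$$

We use the theorem of Small, Stafford and Warfield [20]: a finitely generated algebra of Gelfand–Kirillov dimension at most one has nilpotent prime radical, and its quotient by that radical is a finite module over its noetherian centre. In particular, its simple modules are finite dimensional.

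**Lemma 4.1.** *The algebra $R$ has at most linear growth. Every prime ideal of infinite codimension annihilates infinitely many nonisomorphic members of $\mathcal B$.*

*Proof.* We iterate Bongartz's universal extension. Starting with $\sigma_0=\Gamma$, form triangles
$$\sigma_m\to\sigma_{m+1}\to\bigoplus_j\omega_j\otimes\operatorname{Hom}(\omega_j,\sigma_m[1])\to\sigma_m[1],$$
where $\omega_j$ runs through $\rho,\beta_1,\dots,\beta_k$. The maps $\operatorname{Hom}(\omega,\sigma_m[1])\to\operatorname{Hom}(\omega,\sigma_{m+1}[1])$ vanish. By (P1) and $\dim\operatorname{Hom}(\beta_i,\beta_i[1])=1$, the numbers $\dim\operatorname{Hom}(\omega_j,\sigma_m[1])$ do not increase with $m$. For $\omega_j=\rho$ they vanish when $m\ge1$.

The map $\Gamma\to R$ extends uniquely to $\operatorname{coker}\sigma_m$. Its image $R_m$ thus has dimension $O(m)$. The vanishing of the maps above says that each element of $\operatorname{Hom}(\omega^{-1},R_m)$ comes from $\operatorname{Hom}(\omega^0,R_{m+1})$, where $\omega^{-1},\omega^0$ are the terms of $\omega$. So the generators of $R$ carry $R_m$ into $R_{m+1}$, and the growth is at most linear.

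Let $R'$ be a prime factor ring over which only finitely many members of $\mathcal B$ are modules. Choose $\beta'=\bigoplus\beta_i'$, where $\beta'_i$ has weight $\theta_i$ and its cokernel lies in $\mathcal B$ but is not an $R'$-module. All simple $R'$-modules are perpendicular to $\beta'$. Hence $R'\otimes\beta'$ is invertible, and $R'$ is perpendicular to $\beta'$.

Put $\eta=\sum\theta_i$, and let $R'_m$ be the image of $R_m$. For $m\ge1$, the module $R'_{m+1}/R'_m$ is generated by the $\eta$-stable modules $B_i$. So the integers $\eta(R'_m)$ are nondecreasing. They are $\le0$, since $H^0(\beta',R'_m)=0$. For large $m$, therefore, $R'_{m+1}/R'_m$ is a direct sum of modules $B_i$, and is perpendicular to $\beta'$.

It follows that $H^1(\beta',R'_m)=H^1(\beta',R')=0$ for large $m$, so $\eta(R'_m)=0$. Together with $H^0(\omega,R'_m)=0=H^1(\rho,R'_m)$, this makes $R'_m$ perpendicular to $\omega$. It is then an $R$-submodule containing $1$, and $R'$ is finite dimensional. ∎

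Let $\mathfrak n$ be the prime radical of $R$, and $\overline R=R/\mathfrak n$.

**Lemma 4.2.** *Every ideal $\mathfrak m$ of finite codimension in $R$ contains an element $t$ such that:*

**(a)** *$t$ is central modulo $\mathfrak n$, $\mathfrak nt=0$, and $R$ is a finitely generated left $K[t]$-module;*

**(b)** *$\operatorname{Ext}^1_\Gamma(Y,\overline R)$ is a torsion $K[t]$-module for every $R$-module $Y\in\mathcal T$.*

Here $K[t]$ denotes a polynomial ring acting through $t$.

*Proof.* If $R$ is finite dimensional, take $t=0$. Otherwise the centre $\mathcal O$ of $\overline R$ is a reduced affine algebra of dimension one. After removal of finitely many points, $\operatorname{Spec}\mathcal O$ is a smooth curve over which $\overline R$ is Azumaya. Each closed point $x$ of this curve supports one simple module $B_x$, with $\operatorname{Ext}^1_{\overline R}(B_x,B_x)\ne0$ and $\operatorname{Ext}^2_{\overline R}(B_x,-)=0$. By Lemma 4.1, the points with $B_x\in\mathcal B$ are dense.

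For such $x$ and any simple $R$-module $W$, change of rings gives
$$0\to\operatorname{Ext}^1_{\overline R}(B_x,W)\to\operatorname{Ext}^1_R(B_x,W)\to\operatorname{Hom}(\mathfrak n\otimes_RB_x,W)\to0.$$
By (4), the last term vanishes. As $\overline R$ is a finitely presented algebra, $\mathfrak n/\mathfrak n^2$ is a finitely generated bimodule, hence finitely generated over $\mathcal O\otimes\mathcal O$. So $\mathfrak n\otimes_RB_x$ is finitely generated without simple factor modules, and is zero. By generic freeness, $\mathfrak n/\mathfrak n^2$ is annihilated on the right by an ideal of finite codimension in $\mathcal O$.

By Noether normalization, choose $z\in R$, central modulo $\mathfrak n$, with $\overline R$ finite over $K[z]$. Some nonconstant polynomial $f$ satisfies $f(z)\in\mathfrak m$ and $\mathfrak nf(z)\subseteq\mathfrak n^2$. A high power $t$ of $f(z)$ then satisfies $\mathfrak nt=0$.

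Put $I=RtR$. The finitely generated algebra $R/I$ has a nilpotent ideal of finite codimension, so it is finite dimensional. Hence $I$ is a finitely generated left ideal. Since $\mathfrak nI=0$, it is finitely generated over $K[t]$. This proves (a).

The $\mathcal O$-module $\operatorname{Ext}^1_\Gamma(Y,\overline R)$ is finitely generated, and its fibre at a general $x$ is a sum of copies of $\operatorname{Ext}^1_\Gamma(Y,B_x)$. By (3), this vanishes whenever $B_x\in\mathcal B$ is not a composition factor of $Y$. This proves (b). ∎

A presentation over a finite dimensional factor algebra of $R$ need not come from $\Gamma$, since its weight may be an obstruction. We will lift the cone of a nilpotent endomorphism instead. The idea is modelled on Thomason's use of $X\oplus X[1]$ in [22]. The last step of the proof is a low-degree case of the lifting problem studied by Neeman and Ranicki [16].

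**Proposition 4.3.** *Let $W_1,\dots,W_s$ be nonisomorphic simple $R$-modules, $\mathfrak m$ their common annihilator, and $\Gamma'=R/\mathfrak m^\ell$. Suppose that all maps from $\operatorname{Filt}(W_1,\dots,W_s)$ to $F$ factor through $\Gamma'$-modules. Let $\sigma'$ be a presentation over $\Gamma'$ with cokernel in $\mathcal T$.*

*Then there are a nilpotent endomorphism $\nu$ of $\sigma'$ and a complex $C^\bullet$ of finitely generated projective $\Gamma$-modules in degrees $-2,-1,0$ such that*
$$H^0(C^\bullet,F)=0,\qquad\Gamma'\otimes_\Gamma C^\bullet\simeq\operatorname{cone}\nu.$$

*Proof.* Write $\sigma'\simeq\sigma^\circ\oplus P'[1]$, where $\sigma^\circ$ is the minimal presentation of $\overline Y=\operatorname{coker}\sigma'$.

*Step 1: an endomorphism of a completed module.* Take $t$ as in Lemma 4.2, and $I=RtR$. The complete semilocal ring $\widehat R=\varprojlim R/\mathfrak m^j$ is a finitely generated left $K[[t]]$-module. Lift $\sigma^\circ$ to a presentation over $\widehat R$, with cokernel $\widehat Y$. Then $\Gamma'\otimes\widehat Y=\overline Y$. By our hypothesis on $F$, all finite dimensional factor modules of $\widehat Y$ lie in $\mathcal T$.

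By Chevalley's lemma over $K[[t]]$, the radical-adic and $t$-adic topologies of $\widehat Y$ agree. So $I\widehat Y\supseteq t\widehat Y$ is an open $\widehat R$-submodule, of finite codimension. It is annihilated by $\mathfrak n$, so $t$ acts on it $R$-linearly. Its localization $I\widehat Y[t^{-1}]$ is a finitely generated module over $\overline R\otimes_{K[t]}K((t))$. This algebra is semisimple, because $\overline R$ is semiprime and $K((t))$ is separable over $K(t)$. Lemma 4.2(b) now gives
$$\operatorname{Ext}^1_\Gamma(\widehat Y/I\widehat Y,\,I\widehat Y)[t^{-1}]=0.$$
Hence multiplication by some power of $t$ on $I\widehat Y$ extends to a $\Gamma$-linear map $\phi\colon\widehat Y\to I\widehat Y$. This map is $R$-linear and continuous, so it is an $\widehat R$-endomorphism of $\widehat Y$. Its cokernel is finite dimensional.

Replacing $\phi$ by a power, we may assume that it induces zero on $\overline Y$. As $\widehat Y$ is noetherian, there is $m\ge1$ such that $\phi\colon\phi^m\widehat Y\to\phi^{m+1}\widehat Y$ is bijective. Consider the induced map of finite dimensional modules
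$$\phi\colon Y_1=\widehat Y/\phi^m\widehat Y\longrightarrow Y_2=\widehat Y/\phi^{m+1}\widehat Y.$$

Let $W$ be one of the $W_i$. The natural map $\operatorname{Ext}^1_{\Gamma'}(\overline Y,W)\to\operatorname{Ext}^1_{\widehat R}(\widehat Y,W)$ is bijective, both sides being $H^1(\sigma^\circ,W)$. Consequently
$$\operatorname{Ext}^1_R(Y_1,W)=\operatorname{Ext}^1_{\Gamma'}(\overline Y,W)\oplus\operatorname{Hom}_{\widehat R}(\phi^m\widehat Y,W),$$
and likewise for $Y_2$. By the choice of $m$, the map $\phi$ induces a bijection
$$\frac{\operatorname{Ext}^1_R(Y_2,W)}{\operatorname{Ext}^1_{\Gamma'}(\overline Y,W)}\longrightarrow\frac{\operatorname{Ext}^1_R(Y_1,W)}{\operatorname{Ext}^1_{\Gamma'}(\overline Y,W)}.\tag{5}$$

*Step 2: a complex over $R$.* By Lemma 4.2, $R$ is left noetherian. Choose presentations $\alpha_j\colon R^{a_j}\to R^{b_j}$ of $Y_j$. By adding summands $R\to0$, we can make the differences $a_j-b_j$ equal and as large as we wish. Put
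$$\mu_W(\alpha_j)=H^1(\alpha_j,W)/\operatorname{Ext}^1_{\Gamma'}(\overline Y,W).$$
We have $\Gamma'\otimes\alpha_j\simeq\sigma^\circ\oplus P[1]$, where the projective module $P$ is determined by $\operatorname{Hom}(P,W)\cong\mu_W(\alpha_j)$. It is the same for $j=1,2$, since both weights agree.

Lift $\phi$ to a chain map $f\colon\alpha_1\to\alpha_2$. The map $\mu_W(f)\colon\mu_W(\alpha_2)\to\mu_W(\alpha_1)$ extends (5). Any other linear extension of (5) can be realized, simultaneously for all $W$, as follows. Let $d\colon R^c\to R^{a_2}$ have image $\ker\alpha_2$. Then $\operatorname{Ext}^1_R(Y_2,W)$ is the kernel of
$$d^*\colon H^1(\alpha_2,W)\to\operatorname{Hom}(R^c,W).$$
We may add $du$ to the degree $-1$ component of $f$, for any $u\colon R^{a_1}\to R^c$. By the density theorem, the linear maps $\operatorname{Hom}(u,W_i)$ can be prescribed arbitrarily.

Since $a_j-b_j$ is large, we can thus give each $\mu_W(f)$ corank $\dim\operatorname{Hom}(P',W)$. The component $\sigma^\circ\to\sigma^\circ$ of $\Gamma'\otimes f$ lies in the radical, as it induces zero on $\overline Y$. By Krull–Schmidt, $\Gamma'\otimes f$ is, up to isomorphisms of source and target, the direct sum of an isomorphism and a radical endomorphism $\nu$ of $\sigma^\circ\oplus P'[1]$.

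Thus $G^\bullet=\operatorname{cone}f$ is a complex of finitely generated free $R$-modules in degrees $-2,-1,0$, with
$$\Gamma'\otimes_RG^\bullet\simeq\operatorname{cone}\nu,\qquad H^0(G^\bullet)=\widehat Y/\phi\widehat Y\in\mathcal T.$$

*Step 3: descent to $\Gamma$.* Let $L_0$ be any complex of finitely generated projective $\Gamma$-modules in degrees $-2,-1,0$. Let $L_{j+1}$ be the cone of a map from a finite sum of copies of $\omega$ and $\omega[-1]$ to $L_j$, given by bases of the two Hom spaces. These complexes stay in the same degrees, and $R\otimes L_j\simeq R\otimes L_0$.

Their union $L_\infty$ satisfies $\operatorname{Hom}(\omega,L_\infty)=\operatorname{Hom}(\omega,L_\infty[1])=0$. Equivalently, $H^0(L_\infty)$ is an $R$-module and $H^1(\omega,H^{-1}(L_\infty))=0$. So the unit $L_\infty\to R\otimes L_\infty$ is bijective on $H^0$, and its image on $H^{-1}$ is an $R$-module. Its cone $L'$ therefore has cohomology in degrees $\le-1$, and $H^{-1}(L')$ is an $R$-module. Since $R\otimes R=R$ and $\operatorname{Tor}_1^\Gamma(R,R)=0$, the complex $R\otimes^{\mathbf L}L'$ has cohomology in degrees $\le-2$. Hence $H^{-1}(L')=R\otimes H^{-1}(L')=0$.

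We conclude that every class in $H^0$ or $H^{-1}$ of $R\otimes L_0$ comes from some $L_j$. Start with a free $\Gamma$-module inducing $G^0$. Use this conclusion for $H^0$ to lift $G^{-1}\to G^0$, and take the cone. Then use it for $H^{-1}$ to lift the remaining differential, and take the cone again. We obtain a complex $L_0$ in degrees $-2,-1,0$ with $R\otimes L_0\simeq G^\bullet$.

For this $L_0$, the finite dimensional spaces $H^0(L_j,F)$ form a descending chain, since $H^0(\omega,F)=0$. Their intersection is $\operatorname{Hom}(H^0(G^\bullet),F)=0$. Take $C^\bullet=L_j$ for large $j$. ∎

**Proposition 4.4.** *Let $(h,S,F,X)$ be a datum whose torsion class satisfies* (H)*. Suppose that either*

- *$j=0$ and $Z=X\ne0$; or*
- *$j=1$, $X=0$, and $Z$ is a nonzero summand of $F$.*

*Then there is a complex $C^\bullet$ of finitely generated projective $\Gamma$-modules in degrees $-2,-1,0$ with*
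$$H^*(C^\bullet,S)=0,\qquad H^0(C^\bullet,F)=0,\qquad H^j(C^\bullet,Z)\ne0.$$

*Proof.* By (P2), choose an integral $\theta$ in the relative interior of $\Theta$ whose general presentation $\omega$ satisfies
$$H^0(\omega,S\oplus F)=0=H^1(\omega,S\oplus X).$$
If $\theta(Z)\ne0$, take $C^\bullet=\omega$.

Otherwise, form $F'$, the $W_i$ and $\Gamma'$ as in Corollary 3.4. The module $S\oplus F'\oplus X$ is perpendicular to $\omega$, and so are its stable factors. Thus the $W_i$ are simple $R$-modules, and we may take $\Gamma'=R/\mathfrak m^\ell$. Choose $\theta'$ and a general presentation $\sigma'$ in the same way for the datum over $\Gamma'$.

If $\theta'(Z)\ne0$, then $H^j(\sigma',Z)\ne0$. In this case the complex of Proposition 4.3 is as required. Indeed, $S$ is perpendicular to $\sigma'$, and $H^j(\operatorname{cone}\nu,Z)$ maps onto the nonzero kernel of the nilpotent operator $\nu$ on $H^j(\sigma',Z)$.

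It remains to exclude $\theta'(Z)=0$. We first show that $\sigma'$ is rigid. Write $E'$ for the functor $E$ over $\Gamma'$. Varying a nonrigid summand would give, by (P1) and tameness, infinitely many indecomposable $\Gamma'$-modules $B$ of one dimension with
$$\dim E'(B,B)=1,\qquad\operatorname{Hom}(B,S\oplus F)=0=E'(B,S\oplus X).$$
By (H), almost all of them satisfy (3). Since $\Gamma'\otimes\sigma_B$ is a presentation of $B$, the functor $E'(B,-)$ is a summand of $E(B,-)$ on $\Gamma'\text{-mod}$. On $\mathcal T\cap\Gamma'\text{-mod}$ the latter is $D\operatorname{Hom}(-,B)$, which is indecomposable. So the two functors agree there.

It follows that $B$ is a brick, hence $g_B$-stable, and that $E(B,S\oplus X)=0$, hence $g_B\in\Theta$. By Corollary 3.4(b), $g_B$ vanishes on all $W_i$. Stability forces $B$ to be one of the finitely many $W_i$, a contradiction.

So $\sigma'$ is rigid. Then the simple modules over the localization $R'$ of $\Gamma'$ at $\sigma'$ have independent classes in $K_0(\Gamma'\text{-mod})$; compare Jasso's reduction [14]. To see this, form the first term $\sigma_1$ of the tower in Lemma 4.1 for $\Gamma'$ and $\sigma'$. The module $\operatorname{coker}\sigma_1$ maps onto $R'$, and every map $\Gamma'\to\sigma_1$ extends to $\sigma_1$. So $\operatorname{End}(\sigma_1)$ maps onto the endomorphism ring of $R'\otimes\sigma_1\simeq R'$. Lifting idempotents, we find summands of $\sigma_1$ inducing the indecomposable projective $R'$-modules. Their weights are dual to the classes of the simple $R'$-modules.

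If $\theta'(Z)=0$, this independence contradicts Corollary 3.4(c) for $\Gamma'$ and $\theta'$. ∎

## 5. The two finitistic dimensions

Let $\Lambda$ be tame, with radical $J$. Suppose, for a contradiction, that some module in $\Lambda\text{-Mod}$ has finite projective dimension $n>\operatorname{fin\,dim}\Lambda$. Choose a factor algebra $\Delta$ of minimal dimension admitting $M\in\Delta\text{-Mod}$ with $\operatorname{p\,dim}_\Lambda M=n$.

Then $M$ is faithful over $\Delta$. Moreover, $\Delta$ has no nonzero projective-injective module. Otherwise rejection would yield a module of projective dimension $n$ which is either finite dimensional or defined over a smaller factor algebra. So Proposition 2.2 gives a sequence of $\Delta$-modules
$$0\to P\xrightarrow{\pi}N\to M\to0.$$
Discard from $V$ the nonprojective indecomposable summands which do not occur in $N$.

Let $\Gamma$ be the finite dimensional algebra whose modules are the $K$-linear covariant functors $T\colon\operatorname{add}V\to K\text{-mod}$. Extend these functors to $\operatorname{Add}V$ compatibly with direct sums, and put
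$$h^0T=\ker T(\pi),\qquad h^1T=\operatorname{coker}T(\pi).$$
The snake lemma supplies the exact sequences required in Section 3. Let $\Phi$ be the forgetful functor, and $F_0$ the direct sum of $\Phi$ and the simple functors at the nonprojective indecomposable summands of $V$.

**Claim 1.** $F_0\in\mathcal F$ and $\operatorname{Hom}(\mathcal W,F_0)=0$.

*Proof.* The first assertion holds because $\pi$ is injective and $P$ is projective. For the second, we show that no summand in the definition of $F_0$ has a nonzero subfunctor in $\mathcal W$. The simple functors in question vanish on $P$ but not on $N$, so they are not in $\mathcal W$.

Let $T\subseteq\Phi$ lie in $\mathcal W$. Then $T(N)\subseteq\pi(P)$. Applying $T$ to all maps $\Delta\to N$ shows that $T(\Delta)\subseteq\Delta$ annihilates $M$. Thus $T(\Delta)=0$, whence $T(P)=0$ and $T(N)=0$. By our choice of $V$, we get $T=0$. ∎

**Claim 2.** The torsion class $\mathcal T_0={}^\perp F_0$ is tame and satisfies (H).

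*Proof.* The minimal presentation of $B\in\mathcal T_0$ has the form $\operatorname{Hom}(N_B,-)\to\operatorname{Hom}(P_B,-)$, induced by a radical map $\pi_B\colon P_B\to N_B$ in $\operatorname{add}V$. The condition $\operatorname{Hom}(B,F_0)=0$ says that $P_B$ is projective and $\pi_B$ is injective. We obtain a sequence
$$\delta_B\colon0\to P_B\to N_B\to M_B\to0.$$
It stays exact under $\operatorname{Hom}(V,-)$, since $\operatorname{Ext}^1_\Delta(V,\Delta)=0$. By comparison of resolutions,
$$\operatorname{Hom}_\Delta(M_B,M_Y)\cong\operatorname{Hom}(\sigma_Y,\sigma_B)\qquad(B,Y\in\mathcal T_0).$$
Thus $B\mapsto M_B$ is injective on isomorphism classes and preserves the number of indecomposable summands. Also, $\dim M_B$ is bounded in terms of $\dim B$. Over a dense open subset of any family, the minimal presentations and the modules $M_B$ can be chosen algebraically. Hence $\mathcal T_0$ is tame, by Theorem 0.

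Each $Y\in\mathcal T_0$ is the restriction of $(\delta_Y)_*$ to $\operatorname{add}V$. Therefore
$$E(B,Y)=\operatorname{coker}Y(\pi_B)=(\delta_Y)_*(M_B).$$
A map $M_B\to M_Y$ induces the zero map $Y\to B$ precisely when it lifts to $N_Y$. So $\operatorname{Hom}(Y,B)=\delta_Y^*(M_B)$. If $\tau_\Delta M_B\cong M_B$, the defect formula gives
$$\operatorname{Hom}(Y,\tau_\Gamma B)\cong DE(B,Y)\cong\operatorname{Hom}(Y,B),$$
naturally in $Y\in\mathcal T_0$. By Yoneda's lemma, $B$ is then isomorphic to the torsion submodule of $\tau_\Gamma B$. Thus (H) follows from Theorem 0. ∎

Let $T_i$ be the restriction of $\operatorname{Tor}_i^\Lambda(\Lambda/J,-)$ to $\operatorname{add}V$.

**Claim 3.** There is a complex $N_\bullet\colon N_2\to N_1\to N_0$ in $\operatorname{add}V$, with $N_2\to N_1$ injective, such that $T_i(N_\bullet)$ is acyclic for $n+1\le i\le n+3$ and one of the following holds:

**(i)** $H_1(T_n(N_\bullet))\ne0$;

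**(ii)** $T_n(N_\bullet)$ is acyclic and $H_2(T_{n-1}(N_\bullet))\ne0$.

*Proof.* A minimal projective resolution shows that $\operatorname{Tor}_i^\Lambda(\Lambda/J,M)$ is zero for $i>n$ and nonzero for $i=n$. The long exact sequence for $\pi$ gives $T_i\in\mathcal W$ for $i>n$, and $T_n\in\mathcal F$. It also shows that $T_n\notin\mathcal W$ or $T_{n-1}\notin\mathcal F$.

Let $T'$ be the largest subfunctor of $T_n$ in $\mathcal W$, and put
$$S=T'\oplus T_{n+1}\oplus T_{n+2}\oplus T_{n+3}.$$
If $T_n\notin\mathcal W$, then $Z=T_n/T'$ is a nonzero module in $\mathcal F$ with $\operatorname{Hom}(\mathcal W,Z)=0$. In this case take $F=F_0\oplus Z$, $X=0$ and $j=1$. Otherwise $T'=T_n$ and $T_{n-1}\notin\mathcal F$, so $T_{n-1}$ has a nonzero submodule $X$ with $\operatorname{Hom}(X,\mathcal F)=0$. In this case take $F=F_0$, $Z=X$ and $j=0$.

By Claims 1 and 2, Proposition 4.4 applies in both cases. By Yoneda's lemma, its complex has the form $C^{-k}=\operatorname{Hom}(N_{2-k},-)$ for a complex $N_\bullet$ in $\operatorname{add}V$, and
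$$H^k(C^\bullet,T)=H_{2-k}(T(N_\bullet)).$$
The vanishing of $H^0(C^\bullet,\Phi)$ says that $N_2\to N_1$ is injective. In the first case $H^1(C^\bullet,T_n)\cong H^1(C^\bullet,Z)\ne0$. In the second, $0\ne H^0(C^\bullet,X)\subseteq H^0(C^\bullet,T_{n-1})$. ∎

**Claim 4.** Some finite dimensional $\Lambda$-module has projective dimension $n$ or $n+1$.

*Proof.* Let $Q_\bullet\to N_\bullet$ be a minimal projective resolution over $\Lambda$. Its terms are finitely generated. Consider the spectral sequence
$$E^2_{p,i}=H_p(T_i(N_\bullet))\ \Longrightarrow\ Q_{p+i}/JQ_{p+i}.$$
It has three columns, and its only possible differentials are $E^2_{2,i}\to E^2_{0,i+1}$. All terms of total degree $n+3$ vanish. In case (i) the term $E^2_{1,n}$ survives, and in case (ii) the term $E^2_{2,n-1}$ does. So $Q_{n+3}=0$ and $Q_{n+1}\ne0$.

Since $N_2\to N_1$ is injective, $Q_\bullet$ is exact in degrees $\ge2$. Hence $\cdots\to Q_2\to Q_1$ is a minimal projective resolution of $\operatorname{coker}(Q_2\to Q_1)$. Its length is $n$ or $n+1$. ∎

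Claim 4 contradicts $n>\operatorname{fin\,dim}\Lambda$. Together with Corollary 2.3, this proves our result.

**Theorem 5.1.** *Every tame finite dimensional algebra $\Lambda$ over an algebraically closed field satisfies*
$$\operatorname{fin\,dim}\Lambda=\operatorname{Fin\,dim}\Lambda<\infty.$$

**Remark.** The theorem extends to any finite dimensional algebra $\Lambda$ over a field $k$ such that $\Lambda\otimes_k\bar k$ is tame. Extension of scalars preserves projective dimension, so $\operatorname{Fin\,dim}\Lambda\le\operatorname{Fin\,dim}(\Lambda\otimes\bar k)$. Conversely, a finite dimensional $\Lambda\otimes\bar k$-module of projective dimension $m<\infty$ comes from a module $Y$ over $\Lambda_L=\Lambda\otimes L$, with $L/k$ finite. Since $\operatorname{Hom}_k(L,\Lambda)\cong\Lambda_L$, we have
$$\operatorname{Ext}^m_\Lambda(Y,\Lambda)\cong\operatorname{Ext}^m_{\Lambda_L}(Y,\Lambda_L)\ne0.$$
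So $\operatorname{p\,dim}_\Lambda Y=m$, and $\operatorname{fin\,dim}(\Lambda\otimes\bar k)\le\operatorname{fin\,dim}\Lambda$. Special biserial algebras are tame [23] and remain special biserial under field extension. They are therefore homologically tame over every field, which answers the question of [18].

## References

1. S. Asai and O. Iyama, *Semistable torsion classes and canonical decompositions in Grothendieck groups*, arXiv:2112.14908.
2. M. Auslander and M. Bridger, *Stable module theory*, Mem. Amer. Math. Soc. 94 (1969).
3. M. Auslander, I. Reiten and S. O. Smalø, *Representation Theory of Artin Algebras*, Cambridge Univ. Press, 1995.
4. H. Bass, *Finitistic dimension and a homological generalization of semi-primary rings*, Trans. Amer. Math. Soc. 95 (1960), 466–488.
5. L. Chen, Z. Chen, Y. Wen and W. Xia, *Auslander–Reiten translation and the representation dimension of tame algebras*, arXiv:2611.41684.
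6. W. Crawley-Boevey, *On tame algebras and bocses*, Proc. London Math. Soc. 56 (1988), 451–483.
7. H. Derksen and J. Fei, *General presentations of algebras*, Adv. Math. 278 (2015), 210–237.
8. K. Erdmann, T. Holm, O. Iyama and J. Schröer, *Radical embeddings and representation dimension*, Adv. Math. 185 (2004), 159–177.
9. J. Fei, *Tropical F-polynomials and general presentations*, arXiv:1911.10513.
10. B. Zimmermann-Huisgen, *Homological domino effects and the first finitistic dimension conjecture*, Invent. Math. 108 (1992), 369–383.
11. B. Huisgen-Zimmermann, *Representation-tame algebras need not be homologically tame*, arXiv:1509.07945.
12. K. Igusa and G. Todorov, *On the finitistic global dimension conjecture for Artin algebras*, Fields Inst. Commun. 45 (2005), 201–204.
13. G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, *Non-commutative Edmonds' problem and matrix semi-invariants*, Comput. Complexity 26 (2017), 717–763.
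14. G. Jasso, *Reduction of τ-tilting modules and torsion pairs*, Int. Math. Res. Not. (2015), 7190–7237.
15. A. D. King, *Moduli of representations of finite dimensional algebras*, Quart. J. Math. Oxford 45 (1994), 515–530.
16. A. Neeman and A. Ranicki, *Noncommutative localisation in algebraic K-theory I*, Geom. Topol. 8 (2004), 1385–1425.
17. OpenAI, *An algebra of infinite little finitistic dimension*, preprint, 2026, github.com/openai/math.
18. C. M. Ringel, *Are special biserial algebras homologically tame?*, arXiv:2106.04924.
19. A. H. Schofield, *Representations of Rings over Skew Fields*, Cambridge Univ. Press, 1985.
20. L. W. Small, J. T. Stafford and R. B. Warfield, *Affine algebras of Gelfand–Kirillov dimension one are PI*, Math. Proc. Cambridge Philos. Soc. 97 (1985), 407–414.
21. S. O. Smalø, *The supremum of the difference between the big and little finitistic dimensions is infinite*, Proc. Amer. Math. Soc. 126 (1998), 2619–2622.
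22. R. W. Thomason, *The classification of triangulated subcategories*, Compositio Math. 105 (1997), 1–27.
23. B. Wald and J. Waschbüsch, *Tame biserial algebras*, J. Algebra 95 (1985), 480–500.
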